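\documentclass[11pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\di}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Jst}{J_{\rm st}}
\newcommand{\hq}{/\!\!/}
\newcommand{\so}{\mathsf{o}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sT}{\mathsf{t}}
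\newcommand{\sm}{\mathsf{m}}

\begin{document}
\title{Levi-flat structures on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every almost CR structure of hypersurface type on a closed
manifold of dimension at least five is homotopic to a smooth Levi-flat CR
structure without compact leaves. Hence a closed orientable manifold of odd
dimension admits a smooth codimension one foliation with complex leaves if and
only if its tangent bundle is stably complex.
\end{abstract}
\maketitle

\section{Introduction}
An {\em almost CR structure}, or almost contact structure, on a manifold $M$ of
dimension $2n+1$ is a cooriented hyperplane field $\xi\subset TM$ together with
a complex structure $J$ on the bundle $\xi$. It is a {\em Levi-flat CR structure}
if $\xi$ is tangent to a foliation, called the {\em Levi foliation}, and $J$ is
integrable on each leaf. By Nirenberg's theorem \cite{Ni} this means that $M$ is
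locally CR isomorphic to the hyperplane $\C^n\times\R\subset\C^{n+1}$.

Forstneri\v c and Laurent-Thi\'ebaut \cite{FL} showed how the function theory on
a Levi-flat hypersurface depends on its foliation. They also constructed many
such hypersurfaces by complexifying Reeb components, turbulization and spinning
\cite[\S 9]{FL}. Those examples are open manifolds. Compact examples are much
harder to find, even if no ambient complex manifold is required, and the basic
question is which closed manifolds carry a Levi-flat structure.

For $n=1$ the integrability of $J$ is automatic, and every cooriented plane field
on a closed oriented three-manifold is homotopic to a foliation (Wood \cite{Wo}).
For $n\ge2$ the foliation is provided by Thurston's theorem \cite{Th}, but the
integrability of $J$ is an overdetermined condition. Meersseman and Verjovsky
\cite{MV1} proposed a Levi-flat structure on $S^5$; their manifold turned out to
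be a bundle over the circle \cite{MV2}. As they point out in \cite{MV2}, the
other compact examples known to them come from fibrations, products and group
actions. We know of no general existence theorem in the literature. (For
foliations with symplectic or conformally symplectic leaves see Mitsumatsu
\cite{Mi} and Gironella and Toussaint \cite{GT}.) Our main result answers the
question in all dimensions and for all fundamental groups.

\begin{theorem}
\label{main}
Let $M$ be a closed connected manifold of dimension $2n+1\ge5$. Every almost CR
structure on $M$ is homotopic to a Levi-flat CR structure of class $\cC^\infty$
whose Levi foliation has no compact leaf.
\end{theorem}

This is the analogue for complex leaves of Thurston's theorem, and the Levi-flat
counterpart of the existence theorem for contact structures of Borman, Eliashberg
and Murphy \cite{BEM}.

The proof has three parts. In \S 3 we show that $(\xi,J)$ is the normal bundle of
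a holomorphic Haefliger structure (Theorem \ref{haefliger}). The theorem of
Landweber \cite{La} and Adachi \cite{Ad} gives this only over the
$(n+1)$-skeleton of $M$. In \S 4 and \S 5 we fix a foliation and make $J$
integrable outside of finitely many tubes around transverse arcs. In each tube
$J$ is given by a model from a finite list depending only on $n$
(Proposition \ref{strings}). In \S 6 we remove these defects. Each model can
itself be made integrable outside of smaller copies of the models. We join all
tubes of the same type, large and small, into one long tube, and we change the
foliation so that this tube is filled by a piece through which it runs. Along a
leaf every defect is then replaced by smaller ones, indefinitely, and none
remains. A suitable choice of the route of the tubes ensures that neither the
manifold nor the homotopy class changes.

Several ideas come from elsewhere. The initial foliation is given by a theorem of
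Meigniez \cite{Me}. Our models are relatives of the wrinkles of Eliashberg and
Mishachev \cite{EM1}, and the reduction to a finite list is inspired by the
universal holes of \cite{BEM}. Inserting a piece of a foliation into itself goes
back to Hirsch \cite{Hi} and K.\ Kuperberg \cite{Ku}.

An almost CR structure on a manifold of odd dimension exists precisely when the
tangent bundle is stably complex, since $SO(2n+2)/U(n+1)\to SO/U$ is
$(2n+1)$-connected. In dimension five the only obstruction is the integral
Stiefel--Whitney class $W_3$ \cite[\S 8.1]{Ge}. Together with Wood's theorem we
obtain the following.

\begin{corollary}
A closed orientable manifold $M$ of odd dimension admits a smooth Levi-flat CR
structure if and only if $TM$ is stably complex. If $\dim M=5$, this holds if and
only if $W_3(M)=0$.
\end{corollary}

\begin{corollary}
The CR structure of any closed orientable real hypersurface in a complex
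manifold, for instance the boundary of a strongly pseudoconvex domain, is
homotopic through almost CR structures to a Levi-flat one.
\end{corollary}

The structures in these results are intrinsic. We do not claim that they are
induced by global embeddings into complex manifolds; see \S 7.

\section{Preliminaries}
Throughout, $m=2n\ge4$, smooth means $\cC^\infty$, and $\Jst$ is the standard
complex structure on $\C^n=\R^m$. Foliations of $M$ are smooth, cooriented and of
codimension one. Up to contractible choices, an almost CR structure on an
oriented manifold $M$ is a complex structure on $TM\oplus\R$ compatible with the
orientation. It is therefore a section of a bundle with the simply connected fibre
\[
        Q=SO(2n+2)/U(n+1).
\]
In questions of homotopy it suffices to work with continuous sections.

We use Meigniez's theorem in its relative form.

\begin{theorem}
\label{meigniez}
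{\rm (\cite{Me})}
Let $M_0$ be a compact connected manifold of dimension at least four. Let $\xi$
be a cooriented hyperplane field on $M_0$ which is tangent near $bM_0$ to a
foliation transverse to $bM_0$. If this foliation extends to $M_0$ as a smooth
cooriented Haefliger structure of codimension one, then $\xi$ is homotopic
relative to $bM_0$ to the tangent bundle of a smooth foliation all of whose
leaves are dense.
\end{theorem}

\begin{corollary}
\label{initial}
Every cooriented hyperplane field on a closed connected manifold $M^{m+1}$ is
homotopic to the tangent bundle of a foliation which has dense leaves and a null
homotopic closed transversal.
\end{corollary}

\begin{proof}
Deform the field so that it is tangent to the discs of a solid torus
$S^1\times D^m$ embedded in a ball. The classifying space of smooth cooriented
Haefliger structures of codimension one is simply connected \cite{Ha2}. Hence the
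foliation by these discs extends to $M$ as a Haefliger structure. Apply Theorem
\ref{meigniez} to the complement of the open solid torus.
\end{proof}

A path is {\em positive} if it is positively transverse to the foliation. We
recall two elementary facts (see \cite{CC} for foliation theory). A path composed
of positive arcs, at least one, and of arcs in leaves is homotopic with fixed
ends, within any neighborhood, to a positive path. If all leaves are dense, any
two points are joined by a positive path.

Let $J$ be a complex structure on the tangent bundle of a foliation, integrable
near an embedded positive arc or circle $\gamma\colon I\to M$. Let $B\subset\C^n$
be a closed ball centered at $0$. A {\em flat tube} around $\gamma$ is an
embedding $e$ of a neighborhood of $I\times B$ such that $e(t,0)=\gamma(t)$ and
each $e(t,\cdot)$ is a holomorphic map into a leaf.

\begin{lemma}
\label{tubes}
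Flat tubes exist in every neighborhood of $\gamma$. Suppose that $\gamma$ is an
arc and that flat tubes are given near its ends, the two end discs being disjoint
from each other and from the interior of $\gamma$. Then they can be joined by a
flat tube lying in any given neighborhood of the union of $\gamma$ and these discs.
\end{lemma}

\begin{proof}
Nirenberg's theorem gives germs of flat tubes along short subarcs. On an overlap
two of them differ by a smooth family of germs of biholomorphisms of $(\C^n,0)$.
Such a family can be deformed to the identity: first rescale it to its linear
part, then use the connectedness of $GL_n(\C)$. A cut-off in $t$ therefore patches
the germs together. Finally replace $e(t,z)$ by $e(t,\lambda(t)z)$, where
$\lambda>0$ is small except very near the prescribed ends.
\end{proof}

Let $\Gamma$ be the groupoid of germs of biholomorphisms of $\C^n$. Its
classifying space $B\Gamma$ classifies holomorphic Haefliger structures, or
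{\em $\Gamma$-structures} \cite{Ha2}. The Jacobian matrix defines a map
$\nu\colon B\Gamma\to BGL_n(\C)$ which classifies the normal bundle.

\begin{theorem}
\label{LA}
{\rm (Landweber \cite{La}, Adachi \cite{Ad})}
The homotopy fibre of $\nu$ is $n$-connected.
\end{theorem}

A $\Gamma$-structure on $M$ has a {\em graph} \cite{Ha2}. This is a submersion
$E\to M$ with a section, where $E$ is covered by charts onto open subsets of
$M\times\C^n$ whose transition maps are locally of the form
$(p,z)\mapsto(p,\theta(z))$ with $\theta$ biholomorphic. The vertical tangent
bundle $\cN$ of $E$ is complex, and its restriction to the section is the normal
bundle.

Let $\cL$ be a foliation of $M$. In a chart a smooth section $f$ of $E$ is a map
to $\C^n$, and its differential along the leaves is a well defined homomorphism
$d_\cL f\colon T\cL\to f^*\cN$. A {\em formal solution} is a pair $(f,\Phi)$,
where $\Phi\colon T\cL\to f^*\cN$ is an isomorphism of real bundles. It induces a
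complex structure $J_\Phi$ on $T\cL$. We call it {\em holonomic} on an open set if
$\Phi=d_\cL f$ there. On such a set $J_\Phi$ is integrable.

\section{Holomorphic Haefliger structures}
The following result provides the formal solution from which we start.

\begin{theorem}
\label{haefliger}
Every complex vector bundle of rank $n$ over a CW complex of dimension at most
$2n+1$ is the normal bundle of a $\Gamma$-structure.
\end{theorem}

Let $T=(\C^*)^n$, so that $T\rtimes S_n$ is the group of monomial matrices. Put
$B=BGL_n(\C)$ and $B_1=B(T\rtimes S_n)$. We write $Z\hq G$ for the Borel
construction of an action of $G$ on $Z$. We first construct a $\Gamma$-structure
on a space which is homologically close to $B_1$.

\begin{lemma}
\label{spaces}
There is a diagram $Y_0\to Y_1\leftarrow Y_2\to Y_3$ of spaces over $B_1$ such that
\begin{itemize}
\item[(i)] the map $Y_0\to B$ lifts to $B\Gamma$ up to homotopy,
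\item[(ii)] $Y_0\to Y_1$ is an isomorphism on integral homology,
\item[(iii)] $Y_2\to B_1$ is an isomorphism on homology mod $p$ for every prime $p$,
\item[(iv)] $Y_2\to Y_3$ is a finite covering, and $Y_3\to B_1$ is an isomorphism
on rational homology in degrees $\le 2n$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the set $\cP=\{\so,\sa,\sT,\sm,1,\ldots,n\}$ with the partial order
\[
   \so<\sa,\qquad \sT<\sa,\qquad \sT<\sm,\qquad \so<i\quad(i=1,\ldots,n).
\]
Its nerve is a tree. For $s\in\cP^n$ let $G_s$ be the discrete group of all
automorphisms $g=(g_1,\ldots,g_n)$ of $\C^n$ of the form
\[
 g_i(z)=\begin{cases}
   z_i & \text{if } s_i=\so,\\
   z_i+p_i,\quad p_i\in\Q, & \text{if } s_i\in\{1,\ldots,n\},\\
   2^{q_i}z_i+b_i(z),\quad q_i\in\Z, & \text{if } s_i=\sa,\\
   z_i+b_i(z) & \text{if } s_i=\sT,\\
   \mathbf e(b_i(z))\,z_i & \text{if } s_i=\sm.
 \end{cases}
\]
Here $\mathbf e(z)=\exp(2\pi\sqrt{-1}\,z)$ and
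\[
     b_i(z)=\beta_i+\sum_{k\colon s_k=i} r_kz_k,\qquad \beta_i,r_k\in\Q .
\]
For $s\le s'$ consider the map $\C^n\to\C^n$ which applies $\mathbf e$ to the
coordinates with $(s_i,s'_i)=(\sT,\sm)$ and leaves the others unchanged. It is a
local biholomorphism, equivariant for the evident homomorphism $G_s\to G_{s'}$.
These maps form a diagram over $\cP^n$. The group $S_n$ acts on the diagram by
permuting both the coordinates and the labels $1,\ldots,n$. Put
\[
     Z_0=\operatorname*{hocolim}_{s\in\cP^n}\ \C^n\hq G_s,\qquad Y_0=Z_0\hq S_n .
\]

(i) The space $Y_0$ is the classifying space of a topological category with
objects $(s,z)\in\cP^n\times\C^n$. Its morphisms are generated by the groups
$G_s$, the maps of the diagram, and the permutations. Taking germs is a continuous
functor to $\Gamma$, and it gives a map $Y_0\to B\Gamma$.

Consider a chain of morphisms, without permutations, ending at $s$. The
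off-diagonal entries of all their Jacobian matrices lie in the rows with
$s_i\in\{\sa,\sT,\sm\}$ and in the columns with $s_k\in\{1,\ldots,n\}$. These two
sets of indices are disjoint. Hence multiplying the off-diagonal entries by
$\lambda\in[0,1]$ respects composition. This is an $S_n$-equivariant homotopy from
the Jacobian to its diagonal part. The diagonal part defines maps $Z_0\to BT$ and
$Y_0\to B_1$, and (i) holds.

(ii) Let $X_s$ be $\C^n$ with the coordinates of type $\sa$ omitted, and let
$G'_s$ be the group induced by $G_s$ on $X_s$. Recording the exponents $q_i$ gives
a surjection
\[
      G_s\to \overline G_s=G'_s\times\Z^{\{i\colon s_i=\sa\}}
\]
whose kernel $L_s$ is a rational vector space. Let $Z_1$ and $Z_2$ be the homotopy
colimits of $X_s\hq\overline G_s$ and $X_s\hq G'_s$, respectively, and put
$Y_j=Z_j\hq S_n$ for $j=1,2$. We have maps $Z_0\to Z_1\leftarrow Z_2$, and the
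diagonal part of the Jacobian factors through $Z_1$.

We now use the standard argument that the center kills homology. The central
element of $\overline G_s$ with all $q_i=1$ acts on $H_q(L_s;\Z)=\Lambda^qL_s$ as
multiplication by $2^q$, and it acts trivially on
$H_*(\overline G_s;\Lambda^qL_s)$. For $q>0$ this rational vector space therefore
vanishes. By the Hochschild--Serre spectral sequence, $G_s\to\overline G_s$ is a
homology isomorphism. This proves (ii).

(iii) Let $\mu\subset\C^*$ be the group of roots of unity and
$I(s)=\{i\colon s_i=\sm\}$. The subgroup $\mu^{I(s)}\subset G'_s$ is central, and
the quotient is an iterated central extension of rational vector spaces. Hence the
inclusion of this subgroup is an isomorphism on homology mod $p$. The subdiagram
$X_s\hq\mu^{I(s)}$ is the $n$-th power of a diagram over the tree $\cP$ in which
all spaces are contractible, except for $\C\hq\mu$ at the vertex $\sm$. Its
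homotopy colimit is $(B\mu)^n$. Since $B\mu\to B\C^*$ is an isomorphism on
homology mod $p$, so are $Z_2\to BT$ and $Y_2\to B_1$.

(iv) For each $k$, change the sign of $z_k$ on those $X_s$ with
$s_k\in\{\so,1,\ldots,n\}$, and conjugate the groups $G'_s$ accordingly. This is
an involution of the diagram defining $Z_2$, and it preserves the map to $BT$. Put
\[
       Y_3=Z_2\hq(\{\pm1\}^n\rtimes S_n).
\]
Then $Y_2\to Y_3$ is a finite covering over $B_1$.

We compute the part of $H^*(Z_2;\Q)$ which is invariant under the sign changes.
Filter $\cP^n$ by the number $d$ of entries in $\{\sm,1,\ldots,n\}$. Since $\sa$
is the greatest element of $\{\so,\sa,\sT\}$, the $d$-th subquotient of $Z_2$ is a
wedge indexed by the maximal elements $s\in\cP^n$ having $d$ entries different
from $\sa$. The summand is the total cofibre of the $d$-cube obtained from $s$ by
lowering entries $\sm$ to $\sT$ and numerical entries to $\so$.

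For such $s$, the group $G'_s/\mu^{I(s)}$ is the rational vector space with the
coordinates $p_k$ (for $s_k\in\{1,\ldots,n\}$) and $r_k$ (for $s_k\in I(s)$). Thus
$H^*(G'_s;\Q)$ is the exterior algebra on these classes. The coordinate $z_i$,
$i\in I(s)$, defines a line bundle with the Chern class
\[
       \kappa_i=\pm\sum_{k\colon s_k=i}p_kr_k ;
\]
indeed, over the lattice $p_k,r_k\in\Z$ its circle bundle is the Heisenberg
manifold. Lowering $s_i$ to $\sT$ amounts to removing the zero section of this
bundle. Lowering $s_k$ to $\so$ sets $p_k=r_k=0$. Hence the cohomology of the
cofibre is spanned by the products of the Thom class with those monomials which
contain $p_k$ or $r_k$ for every numerical entry $s_k$.

The $k$-th involution changes the signs of $p_k$ and $r_k$. So there is no
invariant class unless every numerical entry of $s$ belongs to $I(s)$. In that
case there is exactly one, the Thom class times $\prod_kp_kr_k$, and its degree is
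$2d$. To such $s$ we assign the multiindex $\alpha$ with
\[
   \alpha_i=1+\#\{k\colon s_k=i\}\quad(i\in I(s)),\qquad
   \alpha_i=0\quad(i\notin I(s)).
\]
Then $|\alpha|=d$, every multiindex with $|\alpha|\le n$ occurs, and the
$S_n$-orbits of these $s$ correspond to the partitions of $d$. It follows that
$H^*(Y_3;\Q)$ vanishes in odd degrees, and that for $d\le n$ the dimension of
$H^{2d}(Y_3;\Q)$ is at most the number of partitions of $d$. This number is the
dimension of $H^{2d}(B_1;\Q)$.

It remains to see that the monomials of degree $d\le n$ in the generators
$x_1,\ldots,x_n$ of $H^*(BT;\Q)$ are linearly independent on $Z_2$. Given $s$ and
$\alpha$ as above, restrict to the homotopy colimit over
$\prod_k\{\so,\sa,\sT,s_k\}$. Up to homotopy this is a product with one factor for
each $i\in I(s)$. On that factor $x_i$ is the image of the Thom class $U$, so
$x_i^q=U\kappa_i^{q-1}$. By the preceding computation this class is nonzero
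exactly when $q\le\alpha_i$. Thus $x^\alpha$ is the only monomial of degree $d$
with a nonzero restriction. This proves the independence, and hence (iv).
\end{proof}

\noindent\textit{Proof of Theorem \ref{haefliger}.}
The space $B$ has a cell structure with cells of even dimension only. It therefore
suffices to find a section of $\nu$, regarded as a fibration, over the skeleton
$B^{(2n)}$.

We use the stable Euler class of Klein and Williams \cite{KW}. The unreduced
fibrewise suspension of a fibration has two canonical sections. With one of them
as base point, form the fibrewise suspension spectrum. The other section then
defines a class of degree zero in the associated twisted cohomology theory. This
class is natural, and it vanishes if the fibration has a section. The converse
holds if the fibre is $n$-connected and the base is a CW complex of dimension at
most $2n+1$. By Theorem \ref{LA} this applies to $\nu$ over $B^{(2n)}$.

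Let $\cE$ be the parametrized spectrum over $B$ obtained from this suspension
spectrum by killing its homotopy groups above degree $2n$. Let $e\in\cE^0(B)$ be
the image of the Euler class. Over a complex of dimension $2n$ the truncation is
injective in degree zero, so it is enough to prove that $e=0$.

The spectrum $\cE$ has finitely many nonzero homotopy groups, and they form
constant local systems since $B$ is simply connected. Thus for any pair of spaces
over $B$ we have an Atiyah--Hirzebruch spectral sequence with constant
coefficients and finitely many rows. By (i) the class $e$ vanishes on $Y_0$. By
(ii) it vanishes on $Y_1$, and hence on $Y_2$. So $e|_{B_1}$ comes from
$\cE^0(B_1,Y_2)$.

Let $\cD\to\cE$ be the fibrewise homotopy limit of the tower
\[
   \cE\xleftarrow{\ 2\ }\cE\xleftarrow{\ 3\ }\cE\xleftarrow{\ 4\ }\cdots .
\]
The homotopy groups of $\cD$ are rational vector spaces; finitely many are
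nonzero, and none above degree $2n$. By (iii) the groups $H_*(B_1,Y_2;\Z)$ are
uniquely divisible, and hence so are the groups $\cE^*(B_1,Y_2)$. Therefore
$\cD^0(B_1,Y_2)\to\cE^0(B_1,Y_2)$ is an isomorphism. Thus $e|_{B_1}$ is the image
of an element in the kernel of the composition
\[
        \cD^0(B_1)\longrightarrow\cD^0(Y_3)\longrightarrow\cD^0(Y_2).
\]
The first map is injective, because $H^j(B_1,Y_3;\pi_j\cD)=0$ for all $j$ by (iv).
The second is injective by the transfer for a finite covering. Hence $e|_{B_1}=0$.

Finally, the fibre of $B_1\to B$ is the quotient of $U(n)$ by the normalizer of a
maximal torus, a closed manifold of Euler characteristic one. The Becker--Gottlieb
transfer \cite{BG} is a fibrewise stable map whose composition with the projection
has degree one on each fibre. Consequently $\cE^0(B)\to\cE^0(B_1)$ is injective,
and $e=0$. \qed

\section{A finite list of defects}
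Write the points of $\C^n=\R^m$ as $(x,s)\in\R^{m-1}\times\R$. Given smooth
functions $g$ and $w>0$, let $\Phi(g,w)$ be the field of linear isomorphisms
\[
      (\dot x,\dot s)\longmapsto(\dot x,\ \di_xg\cdot\dot x+w\dot s),
\]
and put $J(g,w)=\Phi(g,w)^*\Jst$. The map $(x,g)$ and the field $\Phi(g,w)$ form a
formal solution, which is holonomic where $w=\di_sg$. We use the same notation
when $g$ and $w$ also depend on a transverse parameter $t$.

Fix $r>0$, $\eta>0$ and $\varphi\in\cC_c^\infty(\R^{m-1})$ such that
\begin{equation}
\label{phi}
  \sum_{k\in\Z^{m-1}}\varphi(x-k)=1,\qquad
  \varphi\le0\ \text{ for }|x|\ge r,\qquad
  \varphi<-2\eta\ \text{ for }|x|=r.
\end{equation}
For instance, take $\varphi=2\varphi_0-\varphi_1$, where the integer translates of
each $\varphi_j\ge0$ form a partition of unity, $\varphi_0$ is supported in
$\{|x|<r\}$, and $\varphi_1>0$ on $\{|x|=r\}$. For a family $a=(a_k)$ of integers put
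\[
        h_a(x)=\sum_k a_k\varphi(x-k).
\]
The functions $h_a$ with $a_0=0$ and $|a_k|\le|k|+2$ have only finitely many
restrictions to $\{|x|\le r\}$. Denote these by $h_1,\ldots,h_N$.

Let $D\subset\R^m$ be the closed ball of radius $r$ centered at $0$. For
$i=1,\ldots,N$ choose smooth functions $g_i$ and $w_i>0$ on $\R^m$ such that
\begin{itemize}
\item[(a)] $g_i(x,s)=s$ outside of a compact set,
\item[(b)] $g_i(x,-r)=h_i(x)+\eta$ and $g_i(x,r)=h_i(x)-\varphi(x)-\eta$ for $|x|\le r$,
\item[(c)] $w_i=\di_sg_i$ outside of a compact subset of $\mathring D$.
\end{itemize}
This is possible because the second value in (b) exceeds the first when $|x|$ is
close to $r$; for the remaining $x$ we let $g_i$ decrease only near $s=0$. Fix a
closed ball $\wh D$ of radius $R>r$, centered at $0$, whose interior contains the
supports of all $g_i-s$. For $\tau\in[0,1]$ set
\[
   g_i^\tau=(1-\tau)s+\tau g_i,\qquad w_i^\tau=1-\tau+\tau w_i,\qquad
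   J_i^\tau=J(g_i^\tau,w_i^\tau).
\]
This is a homotopy, supported in the interior of $\wh D$, from $\Jst$ to a
structure $J_i=J_i^1$ which is integrable outside of a compact subset of
$\mathring D$. We also put $J_0^\tau=J_0=\Jst$. All these choices are made once
and for all.

\begin{definition}
Let $J$ be a complex structure on the tangent bundle of a foliation of $M$, and let
\[
  \Delta=\bigl([0,3]\times D\bigr)\cup\bigl(([0,1]\cup[2,3])\times\wh D\bigr)
  \subset\R\times\C^n .
\]
A {\em string of type $i$} is the image of $\Delta$ under an embedding of a
neighborhood of $\Delta$ into $M$ with the following properties. It maps the
levels of $t$ into leaves and respects the coorientation. It pulls $J$ back to
$J_i^{\tau(t)}$, where $\tau$ is a smooth function with values in $[0,1]$, equal
to $0$ near $t=0$ and $t=3$, and to $1$ near $[1,2]$. The image of
$[0,3]\times\{0\}$ is the {\em axis} of the string.
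\end{definition}

In the middle part of a string only a neighborhood of $D$ is embedded, so in
general the defect cannot be removed by decreasing $\tau$.

\begin{lemma}
\label{bricks}
Let $g(x,s,t)$ be a smooth function on an open set $W\subset\R^{m+1}$ such that
$|\di_xg|<1$, and $\di_sg>0$ outside of a compact set. There are smooth functions
$\wt g$ and $w>0$ on $W$ such that $w=\di_s\wt g$ outside of finitely many disjoint
strings of the structure $J(\wt g,w)$. Moreover, $\wt g-g$ has compact support and
can be made uniformly as small as desired.
\end{lemma}

\begin{proof}
\textit{Step 1: Reduction to a slab.}
Choose $\chi\in\cC_c^\infty(W)$ with $0\le\chi\le1$ and $\chi=1$ near
$\{\di_sg\le0\}$. Let $\psi$ be a $1$-periodic function such that $\psi'(0)$ is
large and $\psi'$ is bounded below by a negative number close to $0$. Replace $g$
by $g+\lambda\chi\psi(s/\lambda)$ with a small $\lambda>0$. Then $|\di_xg|<1$ still
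holds, and $\di_sg>0$ wherever $\chi<1$ or $s\in\lambda\Z$.

We treat each slab between two consecutive hyperplanes $s=s^-$ and $s=s^+$ of this
family separately. For small $\lambda$, the set where $\di_sg\le0$ in the slab is a
compact subset of $\Omega\times(s^-,s^+)$, where $\Omega$ is a bounded open set of
points $(x,t)$ and $\overline\Omega\times[s^-,s^+]\subset W$. Put
$g^\pm(x,t)=g(x,s^\pm,t)$. Choose a small $\epsilon>0$ with $g^+-g^->3\epsilon$
near $b\Omega$, and set
\[
        u=g^-+\epsilon,\qquad v=\min\{u,\ g^+-2\epsilon\}.
\]
On a neighborhood of $\overline\Omega$ these functions are locally Lipschitz, with
constant $1$ in $x$. We have $v\le u$, with equality outside of a compact subset
of $\Omega$. From now on $\delta>0$ is small compared with $\epsilon$.

\textit{Step 2: Passing from $u$ to $v$.}
For $l\in\Z$ put
\[
   u_k=\lfloor u(\delta k,\delta l)/\delta\rfloor,\qquad
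   v_k=\lfloor v(\delta k,\delta l)/\delta\rfloor
\]
whenever $(\delta k,\delta l)$ lies in this neighborhood. We pass from $(u_k)$ to
$(v_k)$ by finitely many {\em moves}, each of which lowers one entry by one. To do
so, run through the families $\max\{v_k,\min\{u_k,q\}\}$ for decreasing integers
$q$, changing the entries one at a time. We call this sequence of moves the
{\em $l$-th chain}; it may be empty.

Every intermediate family $a$ satisfies $|a_k-a_{k'}|\le|k-k'|+2$ for indices at a
bounded distance from each other. Hence for a move at the index $k$ there is an
$i\in\{1,\ldots,N\}$ with $h_a(k+x)=a_k+h_i(x)$ for $|x|\le r$. Put
$H_a(x)=\delta h_a(x/\delta)$. For $(x,t)\in\Omega$ with $|t-\delta l|\le\delta$ we have
\begin{equation}
\label{bounds}
\begin{gathered}
   v-O(\delta)\le H_a\le u+O(\delta),\\
   H_a(x)=\delta a_k+O(\delta)\quad\text{if } |x-\delta k|\le R\delta .
\end{gathered}
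\end{equation}
The first function $H_a$ of the chain is $u+O(\delta)$, and the last is
$v+O(\delta)$.

\textit{Step 3: Bricks.}
Assign to the moves disjoint intervals $[s_0-\kappa R,s_0+\kappa R]$ in
$(s^-,s^+)$, where $s_0$ depends on the move and $\kappa>0$ is small. The moves of
all chains with odd $l$ come before those of the chains with even $l$, and the
order within each chain is respected. For a move $a\to a'$ at the index $k$, with
$i$ as in Step 2, we prescribe
\begin{equation}
\label{brick}
\begin{aligned}
  \wt g(\delta k+\delta x',\,s_0+\kappa s',\,t)
     &=\delta a_k+b(t)+\delta g_i^{\tau(t)}(x',s'),\\
  w(\delta k+\delta x',\,s_0+\kappa s',\,t)
     &=(\delta/\kappa)\,w_i^{\tau(t)}(x',s').
\end{aligned}
\end{equation}
Translations and dilations of $\C^n$ are holomorphic, so in the coordinates
$(x',s')$ we have $J(\wt g,w)=J_i^{\tau(t)}$.

The prescription is imposed near a compact set, the {\em brick} of the move, which
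we describe by letting $t$ increase. At first the brick is the large cylinder
$\{|x'|\le R,\ |s'|\le R\}$, we have $b=\epsilon/2$, and $\tau$ increases from $0$
to $1$. Afterwards the brick is only the small cylinder
$\{|x'|\le r,\ |s'|\le r\}$, we have $\tau=1$, and $b$ moves monotonically to its
resting value. This value is $0$ for odd $l$ and $\epsilon$ for even $l$. The brick
stays at rest for some time, and it is then removed by reversing these steps. Each
brick contains a string of type $i$, outside of which (\ref{brick}) gives
$w=\di_s\wt g$.

The bricks of the $l$-th chain are installed one after another while
$l-0.9<t/\delta<l-0.6$. They are removed in the reverse order while
$l+0.6<t/\delta<l+0.9$. An odd chain is installed from its first move to its last,
and an even chain from its last move to its first. At any time at most one odd
chain and one even chain are present, and at least one of the two is complete and
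at rest.

\textit{Step 4: The bricks fit together.}
Fix $(x,t)\in\Omega$ and consider the bricks which meet the segment
$\{x\}\times[s^-,s^+]\times\{t\}$. Each has a bottom value and a top value, namely
the values of (\ref{brick}) at its two ends. We say that a list of bricks
{\em fits between $y$ and $y'$} if $y$ is less than the first bottom value, each
top value is less than the next bottom value, and the last top value is less than
$y'$. For the empty list this means $y<y'$. We claim that the whole list fits
between $g^-$ and $g^+$.

By (b), a small brick of the move $a\to a'$ has the bottom value
$H_a+b+\delta\eta$ and the top value $H_{a'}+b-\delta\eta$. If it misses the
segment, then $H_a\le H_{a'}$ by (\ref{phi}). Hence consecutive resting bricks of
moves leading from $a$ to $a''$ fit between $y$ and $y'$ whenever $y\le H_a+b$ and
$H_{a''}+b\le y'$, with at least one strict inequality. A large brick has the
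bottom and top values $\delta a_k+\epsilon/2\mp R\delta$.

Suppose that the even chain is complete. It leads from $u+\epsilon+O(\delta)$ to
$v+\epsilon+O(\delta)$, so it fits between $u+3\epsilon/4$ and $g^+$. The odd
chain consists of an initial run at rest, leading from $u+O(\delta)$ to some
$H_a$, possibly followed by one brick with $0\le b\le\epsilon/2$. That brick,
whether small or large, has its bottom value above $H_a$. By (\ref{bounds}), its
top value and $H_a$ are both less than $u+3\epsilon/4$. So the odd bricks fit
between $g^-$ and $u+3\epsilon/4$.

Suppose now that the odd chain is complete. It fits between $g^-$ and
$v+\epsilon/4$. The even chain consists of a final run at rest, leading from some
$H_{a'}+\epsilon$ to $v+\epsilon+O(\delta)$, possibly preceded by one brick with
$\epsilon/2\le b\le\epsilon$. That brick has its top value below
$H_{a'}+\epsilon$. By (\ref{bounds}), its bottom value and $H_{a'}+\epsilon$ both
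exceed $v+\epsilon/4$. So the even bricks fit between $v+\epsilon/4$ and $g^+$.
This proves the claim.

\textit{Step 5: Extension.}
By Step 4, on each segment there is a function which equals $g$ near the two ends,
is given by (\ref{brick}) near the bricks, and has a positive derivative
elsewhere. Since the bricks are compact, it extends with the same properties to
the nearby segments. Outside of a compact subset of $\Omega$ we take $g$ itself. A
partition of unity in $(x,t)$ patches these functions to a function $\wt g$. Define
$w$ by (\ref{brick}) on the bricks and by $w=\di_s\wt g$ elsewhere. Finally,
$|\wt g-g|=O(\lambda+\epsilon)$.
\end{proof}

\section{Integrability outside of strings}
We now pass from graphs to arbitrary formal solutions.

\begin{proposition}
\label{strings}
Let $(f,\Phi)$ be a formal solution on a foliated manifold of dimension $m+1$
which is holonomic outside of a compact set. After a compactly supported homotopy
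of formal solutions, it is holonomic outside of finitely many disjoint strings of
the structure $J_\Phi$.
\end{proposition}

\begin{proof}
Cover the compact set by finitely many compact sets, each lying in a foliation
chart over whose closure $f$ takes values in one chart of $E$. We treat them one
at a time. All changes of $f$ will be uniformly small, so the charts of $E$ remain
available.

Suppose that the conclusion holds near a closed set $A$ whose interior contains
the strings constructed so far. Remove those strings from the next chart, and the
interior of $A$ from the next compact set. We are left with an open set
$W\subset\R^{m+1}$ with coordinates $(x,s,t)$, a compact set $C\subset W$, and a
formal solution with $f\colon W\to\C^n$ which is holonomic near $A\cap W$. We must
obtain the conclusion near $C$ by a homotopy with compact support in
$W\setminus A$. Choose compact sets with $C\Subset C_1\Subset C_2\subset W$.

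The condition that $\di_xf\colon\R^{m-1}\to\R^m$ be injective is an open ample
differential relation. Gromov's convex integration theorem, in its relative and
$\cC^0$-dense form \cite[Chapter 18]{EM2}, therefore allows us to assume that
$\Phi=(\di_xf,\mathbf n)$ on $C_2$, where $\mathbf n=\Phi(\di_s)$. We say that a
point of $C_2$ is {\em good} if $\di_sf$ lies strictly on the same side of the
hyperplane $\di_xf(\R^{m-1})$ as $\mathbf n$. Write
$\di_sf\equiv\theta\,\mathbf n$ modulo this hyperplane; the good points are those
with $\theta>0$.

Next we confine the other points to small cells. Choose a smooth function
$0\le\chi\le1$ with compact support in $\mathring C_2\setminus A$, equal to $1$
near $C_1\cap\{\theta\le0\}$. There are constants $\theta_0,\theta_1>0$ such that
$\theta\ge\theta_0$ on $C_1\cap\{\chi<1\}$ and $\theta\ge-\theta_1$ on $C_1$. Let
$\psi$ be a $1$-periodic function with
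\[
     \psi'>-\frac{\theta_0}{2(m+1)},\qquad \psi'(0)>\theta_0+\theta_1 .
\]
Consider the independent linear forms $\ell_0=s$, $\ell_j=s+\epsilon x_j$ for
$1\le j<m$, and $\ell_m=s+t$. For $0<\delta\ll\epsilon\ll1$ put
\[
      \wt f=f+\delta\chi\sum_{j=0}^m\psi(\ell_j/\delta)\,\mathbf n .
\]
Then
\[
   \di_x\wt f=\di_xf+O(\epsilon),\qquad
   \di_s\wt f=\di_sf+\chi\sum_{j=0}^m\psi'(\ell_j/\delta)\,\mathbf n+O(\delta).
\]
Deform $f$ linearly to $\wt f$, keeping $\Phi=(\di_xf,\mathbf n)$ on $C_2$. A point
of $C_1$ is now good if $\chi<1$ there, or if it lies on one of the hyperplanes
$\ell_j\in\delta\Z$. Indeed, in both cases the $\mathbf n$-component of
$\di_s\wt f$ is at least $\theta_0/2-O(\epsilon)$.

These hyperplanes divide the space into closed parallelepipeds of diameter
$O(\delta/\epsilon)$. Consider those which meet $C$. They lie in $C_1$, and their
boundaries consist of good points. Those which contain a point that is not good
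are disjoint from $A$. Replacing $\mathbf n$ by $\di_s\wt f$ through a linear
homotopy with a cut-off, we make the solution holonomic near the boundaries of the
latter cells and near all of the other cells.

Let $P$ be one of the remaining cells. After a unitary change of coordinates in
$\C^n$, the hyperplane $\di_xf(\R^{m-1})$ at the center of $P$ is
$\R^{m-1}\times\{0\}$, and $\mathbf n$ has a positive last component. On the convex
set $P$ the matrix $\di_x\wt f$ is uniformly close to a constant injective matrix.
Hence the first $m-1$ components of $\wt f$, together with $s$ and $t$, form a
foliation chart on $P$. In this chart $\wt f=(x,g)$ with $|\di_xg|<1$, and the good
points are those where $\di_sg>0$.

Apply Lemma \ref{bricks} to $g$ on the interior of $P$. The formal solutions with
a map of the form $(x,g)$, for which $\Phi$ equals the differential in the $x$
directions and sends $\di_s$ to the upper side of the graph, form a contractible
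set. Thus the new solution is homotopic to the old one with compact support in
$\mathring P$. We add the cells meeting $C$ to $A$, and this completes the
inductive step.
\end{proof}

\section{Absorption of strings}
We shall use two operations. In both of them $J$ is integrable outside of finitely
many disjoint strings.

\smallskip
(A) {\em Avoiding strings.} A positive loop, or a positive path with its ends
outside of the strings, can be deformed through positive paths so as to miss the
strings. Indeed, by general position it misses their axes. Radial contraction in
$\C^n$, cut off near each string, is an isotopy which preserves the leaves and
moves the strings arbitrarily close to their axes. Apply its inverse to the path.
The same argument works for paths which begin or end by prolonging an axis, and
for closed tubes in place of strings.

\smallskip
(B) {\em Joining strings.} Suppose that an embedded positive arc prolongs the axis
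of one string to the axis of another string of the same type $i$, and otherwise
misses all strings. By Lemma \ref{tubes} the two end discs $\wh D$ are joined by a
flat tube around the arc. Increase $\tau$ to $1$ along this tube and on the two
adjacent ends. This homotopy of $J$ merges the two strings into one.

\medskip
\noindent\textit{Proof of Theorem \ref{main}.}

\textit{Step 1: Preparation.}
By Corollary \ref{initial} we may assume that the given structure is $(T\cL,J)$,
where $\cL$ has dense leaves and a null homotopic closed transversal $\gamma$. By
Theorem \ref{haefliger}, $J=J_\Phi$ for some formal solution. By Proposition
\ref{strings} we may assume that $J$ is integrable outside of finitely many
disjoint strings, and by (A) that $\gamma$ is embedded and misses them.

Parametrize $\gamma$ by $t\in S^1=\R/8\Z$. Choose a flat tube around $\gamma$ which
misses the strings and whose cross section is a large ball in $\C^n$. Disjoint
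translates of $\wh D$ in this ball give disjoint flat tubes
\[
        T_j\cong S^1\times\wh D,\qquad j=0,\ldots,N,
\]
which we choose disjoint from $\gamma$. On $T_j$ deform $J$ through $J_j^\tau$ to
$J_j$. For $j\ge1$ the structure $J_j$ comes from a formal solution on
$S^1\times\mathring D$ which is holonomic outside of a compact set. Apply
Proposition \ref{strings} to it.

Let $\rho=|z|/r$ be the radial coordinate on $T_j$, so that $D=\{\rho\le1\}$. For
some $\rho_0<1$ we now have the following situation. The structure $J$ is
integrable outside of finitely many disjoint strings of types $1,\ldots,N$. Each
string lies either outside of all $T_j$, or in the part $\{\rho<\rho_0\}$ of some
$T_j$ with $j\ge1$. On $T_j\cap\{\rho\ge\rho_0\}$ we have $J=J_j$.

\textit{Step 2: Surgery.}
In the plane of $(t,\rho)$ choose a smooth convex disc
\[
      \Sigma\subset\{|t|<2,\ \rho_0<\rho\le1\}
\]
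which meets the line $\rho=1$ in the segment $|t|\le1$. Let
$K_j=\Sigma\times S^{m-1}$ be the corresponding subset of $T_j$. The structure is
Levi-flat near $K_j$. Let $V$ be obtained from $M$ by replacing each $K_j$ by the
solid torus
\[
          A_j=b\Sigma\times D .
\]
The part $[-1,1]\times D$ of $A_j$ and the part $[-1,1]\times(\wh D\setminus D)$
of $T_j$ together form a box $P_j=[-1,1]\times\wh D$ in $V$. We give $P_j$ the
product foliation and the structure $J_j$. Together with the structure of $M$,
this defines an almost CR structure on $V$ outside of the interiors of the balls
$A_j\setminus P_j$.

We have performed surgeries on unknotted $(m-1)$-spheres, with their standard
framings, in disjoint balls $B_j\subset M$. Each of them is a connected sum with
$S^1\times S^m$. Thus $V$ is the upper boundary of a cobordism $X$ obtained by
attaching $N+1$ handles of index one to $M\times[0,1]$. The belt sphere of the
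$j$-th handle is, after rounding the corners,
\[
  S_j=(\{0\}\times\wh D)\cup([0,2]\times b\wh D)\cup(\{2\}\times\wh D),
\]
where the first disc lies in $P_j$ and the other two pieces lie in $T_j$. The core
circle of $A_j$ crosses $S_j$ once and misses the other belt spheres.

We claim that our structure extends to an almost complex structure on $X$. Use the
product structure over the complement of the balls $B_j$, and the structure of $M$
on $M\times\{0\}$. The part of $X$ over $B_j$ is $S^1\times D^{m+1}$, and the
structure is prescribed on its boundary minus a ball. This set is homotopy
equivalent to $S^1\vee S_j$, so it suffices to extend the structure over the disc
bounded by $S_j$. The coordinates $(t,z)$ identify $S_j$ with the boundary of the
ball $[0,2]\times\wh D$, and the handle with the product of this ball and an
interval. Along $S_j$ the plane field is $\ker dt$. The complex structure is $J_j$,
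except on the top disc, where by Step 1 it is homotopic to $J_j$ relative to the
boundary. Hence it extends over the ball, and the claim follows. Let $\zeta$ be the
resulting almost CR structure on $V$.

\textit{Step 3: Collecting the strings.}
Take $p=\gamma(4)$ as the base point. Let $\sigma_j\in\pi_1(V)$ be the class of the
circle $S^1\times\{0\}\subset T_j\setminus K_j$, joined to $p$ in the level $t=4$
of the tube around $\gamma$. Then
\[
     \pi_1(V)=\pi_1(M)*\langle\sigma_0\rangle*\cdots*\langle\sigma_N\rangle .
\]
Orient the core of $A_j$ so that it is positive in $P_j$. It goes up on the outer
side of $\Sigma$ and down on the inner side. Since $\gamma$ is null homotopic, its
class is $\sigma_j^{-1}$.

The axis of every string is part of a positive loop at $p$ which lies in
$M\setminus T_0$ and misses all $K_j$ and $P_j$. For a string in $T_j$, prolong the
axis in both directions within $\{\rho<\rho_0\}$ to the level $t=4$, and join it to
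$p$ in that level. For a string outside of the tubes, use the density of the leaves
and push the loop off all $T_j$ by (A). Let $u_i\in\pi_1(V)$ be the product of these
loops over all strings of type $i$, and put $u=u_1\cdots u_N$. The element $u$ does
not involve $\sigma_0$. Set
\begin{equation}
\label{words}
      \omega_0=\sigma_0u,\qquad \omega_j=\sigma_j\sigma_0u\quad(j=1,\ldots,N).
\end{equation}
Every factor is represented by a positive loop. By (A), the class
$\omega_j\sigma_j$ is therefore represented by a positive loop which runs once
along the axis of each string of type $j$, and otherwise misses the strings, the
boxes $P_i$ and the solid tori $A_i$.

In $P_j$ deform $J_j$ to $J_j^{\tau(t)}$, where $\tau=0$ near $t=0$ and $\tau=1$
for $|t|\ge1/4$. The lower and upper halves of $P_j$ now look like the ends of two
strings. We join them by a positive arc. It leaves $P_j$ near the level $t=0$,
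follows $\gamma$ to $p$, runs through the loop just constructed, follows $\gamma$
to the level $t=0$, and returns into $P_j$. By general position these $N+1$ arcs
can be chosen embedded and disjoint.

Apply (B) along all parts of these arcs between consecutive strings. We obtain a
structure $\zeta'$ on $V$, homotopic to $\zeta$. For each $j$ the two ends of
$[-1,1]\times D\subset P_j$ are now joined by a long tube, with cross sections $D$
lying in leaves, near which the complex structure is $J_j$. Parametrize this tube
by $t\in[-1,1]$, keeping the old parameter for $|t|\ge1/2$, and complete it by the
rest of $A_j$. This gives embeddings $c_j$ of neighborhoods of $A_j$ into $V$, with
disjoint images, such that
\begin{itemize}
\item[(1)] $c_j^*\zeta'=\zeta$ near $A_j$,
\item[(2)] $\zeta'$ is Levi-flat outside of $\bigcup_jc_j(A_j)$,
\item[(3)] the core of $c_j(A_j)$ is freely homotopic to
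$(\omega_j\sigma_j)\sigma_j^{-1}=\omega_j$.
\end{itemize}
In (3) we used again that $\gamma$ is null homotopic.

\textit{Step 4: The Levi-flat manifold.}
Remove the solid tori $c_j(A_j)$ from $V$, and glue in the pieces $K_j$ by the maps
$c_j$ on $bK_j=bA_j$:
\[
    M'=\Bigl(V\setminus\bigcup_jc_j(\mathring A_j)\Bigr)\cup\bigcup_jK_j .
\]
An outer collar of $K_j$ in $M$ is also an outer collar of $A_j$ in $V$. By (1),
$c_j$ maps it CR isomorphically onto an outer collar of $c_j(A_j)$. Hence $\zeta'$
and the structures on the $K_j$ glue to a smooth structure on $M'$. By (2) it is
Levi-flat.

\textit{Step 5: The manifold and the homotopy class are unchanged.}
Consider the following automorphisms of $\pi_1(V)$, each of which fixes $\pi_1(M)$
and the generators not mentioned:
\[
   \sigma_j\mapsto\sigma_j^{-1}\ \ (j\ge0),\qquad
   \sigma_j\mapsto\sigma_j\sigma_0\ \ (j\ge1),\qquad
   \sigma_0\mapsto\sigma_0u .
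\]
Applied in this order, they send $\sigma_j^{-1}$ to $\omega_j$ for every $j$. The
first is realized by interchanging the feet of each handle, and the other two by
handle slides; here we use that $u$ does not involve $\sigma_0$. So there is a
diffeomorphism $\Psi$ of $X$, equal to the identity near $M\times\{0\}$, which maps
the core of $A_j$ to a curve homotopic in $V$ to the core of $c_j(A_j)$.

Since $\dim V\ge5$, homotopic links are isotopic. We may therefore assume that
$\Psi=c_j$ on the cores. The two framings of the $j$-th core differ by an element
of $\pi_1(SO(m))=\Z/2$. This can be corrected by twisting the handle
$[-1,1]\times D^{m+1}$ by a loop in $SO(m+1)$. Thus we may assume that $\Psi=c_j$
near $A_j$. Then $\Psi$, extended by the identity of the $K_j$, is a diffeomorphism
$M\to M'$.

The almost complex structure on $X$ and its pull-back by $\Psi$ agree on
$M\times\{0\}$. They are homotopic, because $X$ retracts onto the union of
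$M\times\{0\}$ and finitely many arcs, and $Q$ is simply connected. Hence on $V$ we have
\[
        \zeta\simeq\Psi^*\zeta\simeq\Psi^*\zeta' .
\]
By (1) the two ends of this homotopy agree on $A_j$. Its restriction to
$A_j\simeq S^1$ is thus a loop of structures, classified by an element of
$\pi_2(Q)$. Every such element is also realized by a loop of structures on $V$,
based at $\zeta$, which is constant on the other $A_i$. Indeed, trivialize $TX$ as
a complex bundle on the $j$-th handle $[-1,1]\times D^{m+1}$, and use a map
$[0,1]\times[-1,1]\to Q$ which is constant on the boundary.

After composing with such loops, we can deform the homotopy from $\zeta$ to
$\Psi^*\zeta'$ so that it is constant on all $A_j$. Restrict it to the complement
of the $A_j$, and extend it by the constant homotopy on the $K_j$. The result joins
the structure of Step 1 on $M$ to the pull-back of the Levi-flat structure of $M'$.

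\textit{Step 6: There is no compact leaf.}
For $|t|\le1$ consider the disc $\{t\}\times D\subset T_j$, and remove from it the
cross sections of the long tubes which it contains. We call the result a
{\em tile}; it lies in a leaf of $M'$. Each tile has at least two holes, because
the word $\omega_j\sigma_j$ contains $\sigma_j$ at least twice. In $M'$ every cross
section of a long tube is replaced by a tile, and different cross sections are
replaced by different tiles. Counting holes, we see that a leaf which contains a
tile contains infinitely many. Such a leaf meets some $K_j$ in infinitely many
levels, so it is not compact.

A point of $M'$ outside of the tiles lies on a leaf of $\cL$. In this leaf replace
the discs $\{t\}\times D$, $|t|\le1$, by the corresponding discs of the boxes
$P_j$, and then remove the cross sections of the long tubes. These form a locally
finite family of disjoint balls, which is nonempty since the leaf is dense. What
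remains is connected, lies in a leaf of $M'$, and is adjacent to a tile. So every
leaf of $M'$ contains a tile, and Theorem \ref{main} is proved. \qed

\section{Real analytic structures and hypersurfaces}
Theorem \ref{main} is false in the real analytic category. By Haefliger's theorem
\cite{Ha1}, a closed manifold with finite fundamental group has no real analytic
foliation of codimension one. The reason is that a real analytic foliation has no
null homotopic closed transversal. The same fact underlies the theorem on Stein
compacts in simply connected real analytic Levi-flat hypersurfaces
\cite[Corollary 1.3]{FL}. In our proof such a transversal is what makes the words
(\ref{words}) available.

Our method also does not produce an ambient complex manifold, since the gluing maps
in \S 6 are only smooth in the transverse variable. There is a real obstruction
here. Barrett \cite{Ba} proved that the Reeb foliation of $S^3$ is not the Levi
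foliation of a smooth hypersurface in a complex surface, although it is the Levi
foliation of an abstract Levi-flat structure. By Theorem \ref{main}, any
obstruction in the following problem must come from the embedding.

\begin{problem}
Which almost CR structures on a closed manifold of dimension $2n+1\ge5$ are
homotopic to the structure of a smooth Levi-flat hypersurface in a complex manifold
of dimension $n+1$?
\end{problem}

\end{document}
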